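# Recognizing matrices with boundedly many subdeterminant values

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed d, we give a deterministic polynomial-time algorithm that either computes the set of absolute values of the maximal subdeterminants of an integer matrix, or finds d+1 such values. In particular, Δ-modular matrices can be recognized in polynomial time for every fixed Δ.

## 1. Introduction

For an integer m×n matrix A of rank n, let D(A) be the set of absolute values of its n×n subdeterminants. The matrix is *Δ-modular* if max D(A) ≤ Δ. The following polynomial-time results were known.

- One can test D(A) ⊆ {0,1}, by Seymour's decomposition theorem [16,17], and D(A) ⊆ {0,2}, by a technique from [2]. Matrices with 0 ∉ D(A) are treated in [1] and [8, Lemma 1].
- Glanzer, Stallknecht and Weismantel [8, Theorem 2] compute D(A), or certify |D(A)| ≥ 4, or stop with a *duplicative relation*: two nonzero values with ratio 2.
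- Celaya, Kuhlmann and Weismantel [3] test whether all subdeterminants lie in ±{0,1,a,a+1,2a+1}, for a ∉ {−3,−2,1,2}, and treat two smaller sets. They pose the problem for general finite sets.

To my knowledge, recognizing Δ-modular matrices was open for every Δ ≥ 2. We remove both the limit of three values and the exception for duplicative relations.

**Theorem 1.** For every fixed d there is a deterministic polynomial-time algorithm that, given A, either computes D(A) or finds d+1 different elements of D(A). Every reported value comes with a submatrix attaining it.

The values themselves need not be bounded. The case d=3 recognizes all {a,b,c}-modular matrices, including the bimodular ones. The case d=Δ+1 recognizes Δ-modular matrices, and also totally Δ-modular matrices after appending an identity matrix.

Fixing d is necessary unless P=NP, because the subdeterminants of an incidence matrix determine the odd cycle packing number [10]. Our constants and exponent depend on d and are not explicit. We make no claim about solving the associated integer programs.

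The algorithm rests on a structural theorem. A *line* of a matrix V is a row or a column. A line is *rigid* if it belongs to no square submatrix of determinant ±1. For a set Z of lines put

λ(Z) = rank V[rows in Z, columns not in Z] + rank V[rows not in Z, columns in Z].

A set X of lines is *well-linked* if λ(Z) ≥ min(|X∩Z|, |X∖Z|) for all Z.

**Theorem 2.** For every finite 𝒮 ⊂ ℚ there is a constant c(𝒮) with the following property. If all subdeterminants of V lie in 𝒮, then every well-linked set of rigid lines of V has size at most c(𝒮).

The plan is inspired by the irrelevant vertex technique and the unique linkage theorem of Robertson and Seymour [15]. Section 3.3 follows the recursive understanding method (see [12]). Lemma 15 adapts the use of nested separations in [7,11], and the use of the Desnanot–Jacobi identity follows [3]. We do not use the matroid minor-testing theorem announced in [5].

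## 2. Preliminaries

We transpose the input. An *instance* is a function p(B) = δ·det A_B, where δ ≠ 0 is rational and A is a rational matrix of full row rank with column set E. We set p(B)=0 if B has the wrong size. Deleting a non-coloop or contracting a non-loop of the column matroid gives another instance, whose values are values of p up to sign.

The *tableau* at a basis B is V = A_B⁻¹A_{E∖B}. Its lines are indexed by E. Write V[F] for the submatrix on the lines F. Then p(B△F) = ±p(B) det V[F] whenever V[F] is square.

Every matrix V is a tableau of [I|V], and λ is the matroid connectivity function r(Z)+r(E∖Z)−r(E). Removing a row of V is contraction, and removing a column is deletion. Let κ(S,T) = min{λ(Z) : S ⊆ Z ⊆ E∖T}. We use these standard facts [14].

- The function λ is symmetric and submodular. If λ′ belongs to M∖e or M/e and e ∉ Z, then λ(Z) and λ(Z+e) lie in {λ′(Z), λ′(Z)+1}.
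- For Y,Z ⊆ E−e, the Bixby–Coullard inequality holds:

  λ_{M∖e}(Y) + λ_{M/e}(Z) ≥ λ(Y∩Z) + λ(Y∪Z∪{e}) − 1.  (1)
- By Tutte's linking theorem, some minor on S∪T has λ(S)=κ(S,T).
- The function T ↦ κ(S,T) is a matroid rank function and is computable in polynomial time.

Let (Z,O) partition E, with λ(Z)=t. Choose a basis B such that B∩Z spans Z. In its tableau, the block with rows B∖Z and columns Z∖B vanishes. The block with rows B∩Z and columns O∖B has rank t. Choose a nonsingular t×t submatrix V[P,Q] of it. For S ⊆ Z define

ω(S) = ( δ det[A_S | A_{Q′} | A_{B∖Z}] )_{Q′⊆Q}.

An element of the exterior algebra Λ(ℚ^Q) is *decomposable* if it is a scalar times a wedge product of vectors.

**Lemma 3.** For each S′ ⊆ O there is a decomposable τ(S′) with δ det[A_S|A_{S′}] = ⟨ω(S),τ(S′)⟩ for all S ⊆ Z. The matrix of these determinants, called the *flattening at Z*, has rank 2^t.

*Proof.* If S′ does not span modulo span Z, take τ=0. Otherwise, column operations turn A_{S′} into vectors g₁,…,g_j ∈ span Z followed by vectors congruent to A_{B∖Z} modulo span Z. The latter can be replaced by A_{B∖Z} without changing the determinants. Since Q∪(B∖Z) spans O, each g_i can then be replaced by a combination of the columns in Q. This gives τ.

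The vectors ω((B∩Z)∖P′), for P′ ⊆ P, form a basis. Indeed, up to scaling they are the rows of the compound matrices of V[P,Q]. This gives the rank. ∎

## 3. The algorithm, assuming Theorem 2

### 3.1 Reduction to a fixed set of values

By [8, Lemma 1], in polynomial time we can compute D(A), find d+1 values, or find a zero subdeterminant. So assume 0 ∈ D(A), and let D be the set of values found so far.

Call a basis *bad* if |p(B)| ∉ D. Call an instance *clean* if it has no bad basis. It suffices to test cleanness. If the test fails, remove lines from a tableau as long as it still fails. What remains exhibits a new value. We need at most d+1 rounds.

Call two value sets D,D′ equivalent if an odd bijection φ: ±D → ±D′ preserves all equations s₁s₂ = s₃s₄−s₅s₆, in both directions. Sets of bounded size fall into finitely many classes. Fix an integer representative D′ of each class.

Given a tableau V at B, first check that δ=p(B) and the entries of δV lie in ±D. Then define a new instance by δ′=φ(δ) and δ′V′=φ(δV).

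If the old instance is clean, then δ′ det W′ = φ(δ det W) for all corresponding square submatrices W,W′. This follows by induction on their order s. If W has a nonzero subdeterminant of order s−2, apply the Desnanot–Jacobi identity. Otherwise both determinants vanish. By symmetry, the two instances are both clean or both not clean.

**So we may regard D as fixed.**

An element of an instance that is not clean is *critical* if it lies in all bad bases or in none.

**Lemma 4.** Well-linked sets of critical elements have size at most a constant c=c(D).

*Proof.* Let X be such a set, with |X| ≥ 4, and let B be any bad basis. Two elements x,x′ ∈ X are both rows or both columns of its tableau. As λ({x,x′})=2, they lie in a nonsingular 2×2 submatrix. Its entries and its determinant, multiplied by p(B), lie in ±D. Hence p(B) = (s₁s₂−s₃s₄)/s₅ with all s_i ∈ ±D.

So all values of p lie in a finite set depending only on D. In the tableau at B, the elements of X are rigid. Apply Theorem 2. ∎

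Put k=c+2.

### 3.2 Instances without a large separation

A *tangle of order w* is a family of *small* sets Y with λ(Y)<w. It contains Y or E∖Y whenever λ(Y)<w. No three small sets cover E, and no set E−e is small. Keeping only the sets with λ<k gives its *truncation* to order k. We use three known facts.

- A tangle of a minor on E′ induces a tangle of the same order, in which Y is small when Y∩E′ is [6].
- For a tangle of order k, the function X ↦ min({k} ∪ {λ(Y) : X ⊆ Y, Y small}) is the rank function of a matroid of rank k [4,6]. Call its independent sets *free*. Free sets are clearly well-linked.
- For fixed w, all tangles of order at most w can be listed in polynomial time, with membership tests and truncations [9]. If there is none of order w, a branch decomposition of width at most w exists and can be found in polynomial time [4,13].

Freeness of X, for |X|<k, can be tested in polynomial time. If X is not free, take a small Y ⊇ X with λ(Y) minimum and then Y minimal. Then Y is the unique minimal set attaining κ(X,J) for some J with |J|<k. So we can try all J.

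**Lemma 5.** Fix q. Cleanness is decidable in polynomial time for instances in which every partition with λ<k has a side of size at most q.

*Proof.* Let w>max(q,k).

*Bounded width.* If there is no tangle of order w, work upwards along a rooted branch decomposition. For each displayed set Z, keep one S ⊆ Z for each vector ω(S), up to sign. By Lemma 3, it suffices to consider unions of sets kept at the two children. The coordinates of ω(S) are values of p. So either we find a bad basis, or all lists have bounded size. This decides cleanness.

*Choosing a removal.* Call a matroid *focused* if all its tangles of order w have the same truncation to order k. The input is focused, because sets of size at most q are small in all these tangles.

If M is focused, then so is M∖e or M/e. Otherwise, some Y with λ_{M∖e}(Y)<k distinguishes two tangles of order w of M∖e, and some Z does the same for M/e. Take complements in E−e. Each of Y, Yᶜ, Z, Zᶜ is small in some tangle of order w of M, and not small in another.

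By (1), one of Y∩Z and Yᶜ∩Zᶜ has λ<k. So does one of Y∩Zᶜ and Yᶜ∩Z. Each of these two sets is small in some tangle of order w, hence in all of them. Their union is one of Y, Yᶜ, Z, Zᶜ, and it is then small in all of them too. This is a contradiction.

*The search.* A state is a pair (M,X), where M is a focused minor and |X| ≤ c. Start with X=∅. If M has no tangle of order w, solve it as above. Otherwise, X will be free in the common truncation. Choose e such that X+e is free, and choose a focused M′ ∈ {M∖e, M/e}. Branch to (M′,X), and also to (M,X+e) if |X|<c.

The set X stays free in M′ whenever M′ has a tangle of order w. Indeed, a small Y ⊇ X with λ_{M′}(Y)<|X| would give a small set Y+e in M with λ(Y+e) ≤ |X|. The search tree has O(|E|^{c+1}) nodes.

If the input is clean, so is every leaf. Conversely, suppose M is not clean and all elements of X are critical. If M′ is not clean, the first child has the same two properties. If M′ is clean, then e is critical. By Lemma 4, the second child then exists and has these properties. So some leaf is not clean. ∎

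### 3.3 General instances

Suppose λ(Z)<k, and use the notation of Lemma 3. We always check that p(B) and the entries of p(B)V lie in ±D, and stop if they do not.

Call a decomposable τ *harmless* if ⟨ω(S),τ⟩ ∈ ±D for all S ⊆ Z. The instance is clean exactly when every τ(S′) is harmless.

The conditions for the sets (B∩Z)∖P′ leave at most (2|D|)^{2^k} candidates for a harmless τ. For each decomposable candidate, S ↦ ⟨ω(S),τ⟩ is zero or is an instance on Z, obtained by projecting along fixed vectors. So a bounded number of cleanness tests on Z determines all harmless vectors.

The *side* Z consists of p(B) and V[Z∪Q]. Its *signature* consists of p(B), V[P,Q] and the set of harmless vectors. There are finitely many signatures. Fix one representative side for each signature that occurs, and let q bound their sizes.

We can replace Z by its representative Z′. Keep V[O∪P] and the zero block, and define the remaining block by

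V′[B∩Z′, O∖B] = V′[B∩Z′,Q] · V[P,Q]⁻¹ · V[P,O∖B].

This does not change the vectors τ(S′), so it preserves cleanness.

While some partition with λ<k has both sides larger than q, replace its smaller side, using recursive calls. Such a partition is found by computing κ for all pairs of disjoint (q+1)-sets. When none remains, apply Lemma 5.

For an instance with n elements, the replaced sides have sizes q < n_i ≤ n/2 with Σ(n_i−q) ≤ n. Hence Σn_i ≤ (q+1)n. The running time satisfies T(n) ≤ n^{O(1)} + O(1)·ΣT(n_i). Induction gives T(n)=O(n^a) for a large constant a. This proves Theorem 1 from Theorem 2.

## 4. Bands

Fix a finite set 𝒮=−𝒮 containing 0 and 1. An *𝒮-matrix* has all subdeterminants in 𝒮. Bounds below may depend on 𝒮.

A *band* is a triple (α,γ,β) of finite matrices with common row and column indices, called *types*. It describes an infinite matrix with a line (z,i) for each type z and each *level* i ∈ ℚ. The entry in row (a,i) and column (b,j) is

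α_{ab} if i<j,  γ_{ab} if i=j,  β_{ab} if i>j.

We require this matrix to be an 𝒮-matrix. A type is *rigid* if its lines are rigid.

Put Γ=β−α. We also write Γ for the bipartite graph of its nonzero entries. Define a digraph H on the types: for a row type a and a column type b,

a→b if γ_{ab} ≠ β_{ab},  b→a if γ_{ab} ≠ α_{ab}.

Let G be the underlying graph of H. It contains Γ.

The *ends* of a row type a are the rows a⁻=α_{a·} and a⁺=β_{a·}. The ends of a column type b are b⁻=β_{·b} and b⁺=α_{·b}. They describe a line placed below or above all other lines. The *vector* of z is (z⁻,z⁺). Two types are *twins* if their vectors agree up to sign.

A band is *plain* if γ=α. Its finite submatrices can all be obtained with lines at pairwise different levels. So replacing γ by α in any band gives a plain band, and rigid types stay rigid. We may transpose a band, reverse its levels, or negate a type.

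**Extraction.** Suppose 𝒮-matrices contain arbitrarily long sequences of tuples of lines, and the tuples have bounded length. By Ramsey's theorem, arbitrarily long subsequences *realize* one fixed band, with the i-th tuple as level i. Different tuples may share lines. Positions holding rigid lines give rigid types. Any further finite data about tuples or pairs of tuples can also be made homogeneous.

We need one special case.

**(E)** From arbitrarily large sets of pairwise different rows, we can extract a band with one row type, taken from these sets, one column type, and γ ≠ β.

To see this, choose a column that is not constant on the set. Keep the rows with its most frequent value, pair the column with a discarded row, and repeat.

**Lemma 6.**

(a) No rigid type lies on a directed cycle of H.

(b) The infinite matrix described by (0,0,Γ), called the *pure matrix*, is totally unimodular.

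(c) In a plain band, every Γ-neighbor of a rigid type is rigid.

*Proof.* (a) Restrict the band to a shortest directed cycle through the type. This cycle has no shortcuts. So P=γ−α and Q=γ−β are each triangular with nonzero diagonal, in suitable orders.

Let W_m be the submatrix on m levels. Subtracting α from every block leaves a block triangular matrix with P on the diagonal and Γ below it. The matrix determinant lemma and forward substitution give

det W_m = (det P)^m det(I+αΣ_m), where Σ₀=0 and Σ_m=P⁻¹(QΣ_{m−1}+I).

Modulo a large prime, this recurrence is a bijection of a finite set. So Σ_m ≡ 0 and (det P)^m ≡ 1 for some m ≥ 1. Choose the prime so that reduction is injective on 𝒮. Then det W_m=1, contradicting rigidity.

(b) Let W be a square submatrix of the pure matrix. Taking m copies at successive ranges of levels gives determinant (det W)^m. Each pure row is a row of the plain band minus a row of the same type placed below everything. Expand by multilinearity. A nonzero term uses each subtracted row at most once. So (det W)^m is a sum of polynomially many elements of 𝒮. Its denominator is bounded and its growth is polynomial, so det W ∈ {0,±1}.

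(c) Let ab be an edge of Γ. Suppose a submatrix of determinant ±1, with all levels different, contains a line (a,i). Add (b,i+ε) and (a,i+2ε). The two lines of type a differ only at the new line of type b, and by Γ_{ab}=±1. So the determinant is still ±1. Thus if a is not rigid, neither is b. The argument is symmetric in a and b. ∎

## 5. Rigid plain bands have no long induced path

Throughout this section, adjacency between types refers to Γ.

### 5.1 Point configurations

We use the following observation twice.

**(C)** Let s₁,…,s_n be affinely independent modulo a vector o ≠ 0. Add o to j ≥ 1 of the n cyclic differences s_{i+1}−s_i. The resulting vectors sum to jo. So they have determinant ±j relative to the basis s₂−s₁,…,s_n−s_{n−1},o.

For a finite point set P, let ν(P) be the number of absolute values of determinants of bases of span(P−P) chosen from P−P. Passing to a subset cannot increase ν. A point is *dependent* if it occurs in an affine dependency of P.

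**Lemma 7.** For each v there is m(v) such that any P with ν(P) ≤ v has fewer than m(v) dependent points.

*Proof.* We use induction on v. Let C be the support of a minimal affine dependency, so |C| ≥ 3. A spanning forest on C with two components has determinant proportional to the sum of the coefficients on one component. Partial sums of coefficients with the more frequent sign give ν(C) ≥ max(2,|C|/2). This settles v=1 and gives |C| ≤ 2v.

Let P′ be the image of P modulo U=span(C−C). Determinants for C and for P′ multiply, so ν(P′) ≤ v−1. A dependent point stays dependent unless it has the same image as another point. It therefore suffices to bound the number of pairs with equal images.

By Cramer's rule, a subspace of dimension u contains at most (2v+1)^u vectors of P−P. So if there are very many such pairs, many of them have the form (s_i,s_i+o) for one o ∈ U∖{0}. By the same bound, we can choose v+2 of these s_i affinely independent modulo o. Now (C) contradicts ν(P) ≤ v. ∎

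**The grid model.** Suppose some types induce a tree in Γ in which all column types have degree two. After negating types, this part of Γ is the incidence matrix of an oriented tree Y. Take its rows at levels 1,…,N and its columns at levels ½,…,N+½. Call the resulting matrix V.

Let L₀ be the space of vectors that are constant on the rows of each type, and put s(a,j)=Σ_{i>j} e_{(a,i)}. Column (b,j+½) equals Σ_a Γ_{ab}s(a,j)+t_b for some t_b ∈ L₀. Since Y is a tree, we can choose o_a ∈ L₀ with Σ_a Γ_{ab}o_a=t_b for all b.

Assign the point o_a+s(a,j) to the vertex (a,j) of the Cartesian product of Y with the path 0,…,N. Up to sign, the columns of [I|V] are then the differences along the edges of this graph. We call the edges corresponding to columns of V *rungs*.

Vertices with j ∈ {0,N} are *boundary* vertices, and their points lie in L₀. The points of the *inner* vertices are linearly independent modulo L₀.

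**Lemma 8.** Let a₁,b,a₂,c,a₃ be an induced path. If b′ is adjacent to a₁ and a₂ but not to a₃, then b′ and b are twins.

*Proof.* We may assume the a_i are row types. By Lemma 6(b), after negating b′ if needed, b and b′ have the same Γ-entries on a₁,a₂,a₃.

Use the grid model of the path. Add a row of every type below all columns, and another above all columns. Allow arbitrary entries in these coordinates in L₀. At every level, column b′ equals column b plus one fixed o ∈ L₀. If b and b′ are not twins, then o ≠ 0.

Take a cycle on inner vertices that zigzags between a₁ and a₂ many times and returns along a₃. On the rungs that it crosses from a₂ to a₁, we may use either b or b′. By (C), we obtain more than |𝒮| determinant values, a contradiction. ∎

### 5.2 No branching

Put m=m(|𝒮|) and ℓ=2(m+3). A *spider* consists of three paths, of lengths 2, ℓ and ℓ, that share one endpoint and are otherwise disjoint.

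**Lemma 9.** In a plain band with all types rigid, Γ has no induced spider.

*Proof.* Suppose there is one. We may assume its center is a row type. Use its grid model with N large. The tree Y has two legs of m+3 vertices and one extra leaf at the center.

*Routing.* Given at most m+3 boundary vertices, there are disjoint trees, pairwise joined by edges, such that each tree contains a rung, one of the given vertices, and no other boundary vertex.

To construct them, regard j as time and each tree as the trace of a token on Y. At an inner time, one token may move to an empty neighbor. The tokens can be gathered in one leg. They can then be permuted arbitrarily, using the other leg and the extra leaf for parking. So every two tokens can be made adjacent at some time. Tokens for vertices with j=N are introduced after the others are gathered, and go to their destinations after the others are discarded.

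*There are fewer than m dependent points.* Consider the set of distinct points of the grid model. Only boundary points can be dependent. Suppose at least m are. We repeatedly take the quotient by a nonzero difference along a boundary edge. We stop when some set of at most m+3 boundary points has at least m points that are dependent within that set.

We can stop if there are exactly m or m+1 dependent points. We can also stop if at least m points lie in dependencies with support of size at most four.

Otherwise, at least three boundary points lie in no such short dependency. The boundary graph has two components, so one of these points, s, is joined by a boundary edge to a different point t. Taking the quotient by s−t identifies no other pair of points, since that would put s in a short dependency. The number of dependent points thus drops by at most two, and remains at least m. So the process eventually stops.

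Apply the routing to one vertex for each point of the final set, and contract the trees. Their edges are independent modulo L₀, so the boundary configuration is unaffected. All differences of the final set now occur in a minor of [I|V]. Hence this set has ν ≤ |𝒮|, contradicting Lemma 7.

*Rerouting.* Identify vertices that have equal points, and let K be the space of affine dependencies of the points. The columns of I form a spanning forest with dim K+1 components.

Consider any spanning forest with this many components. Summing coefficients over components maps K to the space of vectors with sum zero indexed by the components. Up to a fixed factor and a sign, the determinant of the forest is the determinant of this map. It therefore depends only on how the forest partitions the dependent points. If K ≠ 0, nonsingularity also shows that every component of the forest of I contains a dependent point.

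Apply the routing to the dependent points, or to one arbitrary boundary point if K=0. Join the trees according to the partition given by I. Extend the result to a spanning forest without new components. This forest has determinant ±1 and contains a rung, contradicting rigidity. ∎

**Lemma 10.** In a plain band with all types rigid, let z be the middle vertex of an induced path Π of length 8ℓ. Suppose y is adjacent to z and to a type y′ that is not a twin of z. Then y is a twin of a neighbor of z on Π.

*Proof.* First, any type outside Π has at most two neighbors on Π. Say it is a column type u. Normalize the columns between consecutive rows of Π to e_i−e_{i+1}. In the pure matrix, place these columns lowest, and place each row of Π above or below u at will. The resulting determinants are, up to sign, all subset sums of the Γ-entries of u on Π. By Lemma 6(b), at most one entry is 1 and at most one is −1.

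We may assume y ∉ Π. Shorten Π around z so that neither y nor y′ has a neighbor among its first ℓ or last ℓ vertices. This is possible because at most three vertices on either side must be avoided.

Suppose y or y′ lies outside Π and has two neighbors on it. If they are at distance at least four, we get an induced spider: one long leg passes through this type, and the short leg uses the bypassed part of Π. So they are at distance two. By Lemma 8, the type is a twin of the vertex between them.

We are therefore done unless z is the only neighbor of y on Π. In that case y′ is not a twin of any vertex of Π, so it has at most one neighbor on Π. If it has none, we get a spider. So it has exactly one, say h. We construct a determinant ±2 in the pure matrix.

Assume z is a row type. Read a submatrix of the pure matrix from the highest level down, as a linear system. Each row type is a register, initially 0. A row gives its register a new unknown value. A column b imposes the equation Σ_a Γ_{ab}x_a=0 on the current values. This changes variables unimodularly, so it preserves the determinant up to sign. A row followed by an adjacent column acts as an assignment, with pivot ±1.

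Let ξ be the register y′. Number the registers of Π and choose signs so that:

- h reads x₀−x₁=ξ;
- the other inner columns of Π read x_i=x_{i+1};
- y reads x_j=±ξ, where j ≥ 1.

Perform the following steps.

1. Give x₀ an unknown value θ, and copy it to x₁,…,x_{j+1}. Here ξ=0.
2. Use y to set x_j=0, and copy this zero down to x₁.
3. Use h to set ξ=θ.
4. Copy x_{−1}=0 to x₀, and copy x_{j+1}=θ down to x₁.
5. Impose h.

The last equation is 2θ=0. So the determinant is ±2, contradicting Lemma 6(b). ∎

### 5.3 Paths

In this subsection the band is plain, all types are rigid, and Γ is a path. Two ends of different types are *mates* if they agree up to sign. An end is *regular* if it has a mate, and the type of each of its mates is at distance more than two from its own.

**Lemma 11.** All but boundedly many ends are regular.

*Proof.* We first describe an extraction that we use twice.

*Windows.* Suppose such bands contain arbitrarily long sequences U₁,U₂,… of sets of types, of bounded size. Let N be a constant much larger than this size. Tuple i consists of the rows of the types in U_i at levels 0,…,N, and the columns at levels ½,…,N−½. Its extreme rows represent the row ends.

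Extract a band (α′,γ′,β′), also making equality and adjacency of the original types homogeneous. All new types are rigid, so its digraph H′ is acyclic. In particular, each entry of γ′ equals the corresponding entry of α′ or β′.

Call a position u *fixed* if its type u_i does not depend on i, and *moving* otherwise. Lines of fixed positions are isolated in H′. Since Γ has maximum degree two, homogeneity implies that a moving u_i is neither equal nor adjacent to a member of U_j for j ≠ i. So all lines of a moving position have the same vector in the new band. We may thus regard Γ′ as a graph on positions. A *window* is a component of Γ on the moving positions.

Along an edge of a window, γ′ takes two values. So this is an edge of Γ′, and its arcs all go up in level or all go down. Consecutive edges behave alike, since otherwise there is a directed 4-cycle. Call lines *earliest* or *latest* according to this common direction. In a window with an edge, the earliest line of any position reaches the latest line of any position.

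For two moving positions not adjacent in Γ, all pairs of their lines have the same arcs. Acyclicity now gives:

**(W)** Each window is an induced path of Γ′. No closed directed walk in the digraph of windows visits two different windows.

*First extraction.* Suppose the lemma fails. By symmetry, there are paths with arbitrarily many irregular row ends a_i⁺, far from the endpoints. Apply the extraction to the balls U_i of radius 4ℓ around a_i.

By (W), a row at distance two from a has a Γ′-neighbor that a does not have. So its ends differ from ±a_i⁺ on columns of other balls. Hence a_i⁺ has no mate at all.

Reverse the sequence if necessary so that arcs go up in level. Then (α′,β′)=(α,β) on the edges of the window. It follows that a_{i+1}⁻ agrees with a_i⁺ on all columns of all the balls.

Among the ends of types other than a_i, and their negatives, choose r_i that agrees with a_i⁺ on all these columns. Choose it so that the set C_i of columns where they differ is smallest. Then C_i ≠ ∅, and we pick b_i ∈ C_i.

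For each end of a neighbor of b_i, with either sign, pick a *witness* if there is one. A witness is a column outside C_i on which that signed end differs from a_i⁺.

*Second extraction.* Add to U_i the type of r_i, the witnesses, and the ball of radius 4ℓ around b_i. Extract again, and drop the index i.

The rows r and a⁺ agree on the columns of all the original balls. By Lemma 8, applied to the plain version of the new band, they have the same vector. Two rows with the same vector differ on a column of their tuple exactly when there is a directed path of length two between them through that column.

Suppose r→b→a⁺. Let c be a Γ-neighbor of a. Then c→a⁺, and hence c→r. Since b is not Γ-adjacent to a, we get the cycle b→a⁻→c→r→b. Therefore

a⁺→b→r.

In particular b is moving, and by (W) it lies in a different window from a.

Apply Lemma 10 with z=b and y=a. This is possible because the two neighbors of a in its window are not twins of each other. So a is a twin of a neighbor of b in the window of b. Let r″ be the earliest end of that neighbor, signed to have the same vector as a. Then r″→b, so r″ agrees with a⁺ on b.

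Suppose a witness b° was picked for r″. There are two cases.

- If a⁺→b°→r″, then r→b°, because b° ∉ C_i. This gives the cycle r→b°→r″→b→r.
- If r″→b°→a⁺, then adding a⁺→b contradicts (W).

So r″ has no witness, and it differs from a⁺ only within C_i−b_i. This contradicts the choice of r_i. ∎

**Lemma 12.** The path Γ has bounded length.

*Proof.* Suppose not. Passing to subpaths and negating types, we get paths b₁,a₁,…,b_n,a_n with arbitrarily large n. Here row a_i of Γ is e_i−e_{i+1}, with e_{n+1}=0.

*Step 1: mates come in parallel intervals.* The ends z⁻ form one copy of the path, and the ends z⁺ form another. Neighbors of an end are taken in its own copy.

Let x be a regular end with a mate x′, and let y be a regular neighbor of x. We claim that every mate of y is a neighbor of x′. Say x and x′ belong to row types a and a′, and x=σx′. For a column end u, the number u(a)−σu(a′) is nonzero exactly when u is a neighbor of x or of x′. It is therefore nonzero for every mate of y. Such a mate is not a neighbor of x, as y is regular. This proves the claim.

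Call x *good* if it is regular and has two regular neighbors. Mates of these two neighbors are different from each other, and each mate of x is adjacent to both. So x has a unique mate.

Any end is the mate of at most two good ends, because these must have the same type. So all but boundedly many ends are good and have a good mate. On these ends, taking mates is an involution that preserves adjacency. It therefore permutes their maximal intervals. It maps no interval to itself, since it would then fix an end or exchange a row end with a column end.

Thus all but boundedly many column ends lie in boundedly many pairs of intervals. In each pair, mates are matched in the same order or in reverse order. The ends of b₁ are unmatched.

*Step 2: a linear system.* Consider a square submatrix W with all levels different. Give each row an unknown multiplier, and introduce an unknown y⁻ ∈ ℚⁿ. Start with y=y⁻ and go up through the levels:

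- a row of type a with multiplier g subtracts gΓ_{a·} from y;
- a column of type b_i imposes the equation y_i=0.

Call the final vector y⁺, and impose the n *closing equations*

Ω(y⁻,y⁺) := y⁻ − βᵀ(Γᵀ)⁻¹(y⁻−y⁺) = 0.

They say that y⁻=βᵀḡ, where ḡ sums the multipliers by type. Eliminating y⁻ leaves the system with matrix Wᵀ. So the whole system has determinant ±det W. Note also that Ω(y,y)=y.

The coordinates of (y⁻,y⁺) correspond to the column ends, and the kernel of Ω is {(βᵀg,αᵀg) : g ∈ ℚⁿ}. So each matched pair x=±x′ gives an equation y_x=±y_{x′} in the row space of Ω.

Now work modulo a fixed prime for which reduction is defined and injective on 𝒮. The pair equations have disjoint supports, so they are independent. By a change of basis of determinant 1, replace Ω by these equations and a bounded, positive number of *extra equations*.

*Step 3: comparing two paths.* Each pair of intervals gives a word over a fixed finite alphabet, with one letter for each matched pair of column ends. A letter records the sign of the pair and the coefficients of its two ends in the extra equations. The remaining information has only finitely many possibilities. It consists of the arrangement, pairing and orientation of the intervals, and the places and coefficients of the unmatched ends.

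By Higman's lemma, there are two paths, with parameters n′<n, that have the same remaining information, and such that each word of the first is a subsequence of the corresponding word of the second.

So we can *omit* n−n′ matched pairs of the longer path, with n−n′ omitted ends in each copy, and obtain the closing equations of the shorter path. Here omitting a pair means setting its two coordinates to zero and dropping its equation. Call the other column ends *kept*.

*Step 4: constructing W.* In each omitted pair, call one end primary and the other secondary. By counting, the number of primary lower ends equals the number of secondary upper ends.

A row a_i followed by a column b_i or b_{i+1} moves the content of one of the coordinates y_i,y_{i+1} to the other, leaving zero behind. This eliminates the multiplier with pivot ±1. A row alone splits off a new unknown from a coordinate into an adjacent empty coordinate. Build W for the longer path as follows.

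1. Use one column to impose y_x=0 for each primary lower end x.
2. By moves, add the content of each omitted lower position to a nearest kept position.
3. For each secondary upper end, split off one new unknown from a kept content, so that all contents occur in the order of their intended upper ends.
4. Move the contents, in order, to the kept and secondary upper positions.

There are never more than n contents, so moves can make room for each split. The primary upper positions finish at zero. The matrix W is square and nonempty.

Eliminate the multipliers of the moves. The equations from item 1 and those of the omitted pairs then force all omitted lower coordinates and all new unknowns to vanish, with pivots ±1. What remains is the closing system of the shorter path with y⁺=y⁻. Its determinant is ±1.

So det W ≡ ±1, and hence det W=±1. This contradicts rigidity. ∎

## 6. Components of rigid types are small

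**Lemma 13.** In any band, the Γ-component of a rigid type contains at most ρ₀=ρ₀(𝒮) different vectors.

*Proof.* We may assume the band is plain. By Lemma 6(c), all types in the component are rigid. By Lemma 12, the component has bounded diameter. Types with equal vectors have equal neighborhoods. So it suffices to bound the number of different vectors among the neighbors of one type a, say a row type.

Suppose there is no bound. Apply (E), transposed, to these columns of the matrix formed by all row ends. We get long sequences of row ends r_i and neighbors b_i of a that realize a 1×1 band (α₀,γ₀,β₀) whose three entries are not all equal. We may assume (α_{ab_i},β_{ab_i}) is constant. Lemma 6(a) gives α₀ ≠ β₀.

Form new tuples consisting of:

- the row end r=r_{3i+1};
- the column b′=b_{3i+2} at level 3i;
- the row a at level 3i+1;
- the column b=b_{3i} at level 3i+2.

They realize a band with the directed cycle b→r→b′→a→b. This contradicts Lemma 6(a). ∎

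For a set Z of types, let ρ(Z) be the dimension of the span of the vectors of its row types, plus the same dimension for its column types.

**Lemma 14.** In any band, the G-component Z of a rigid type x has ρ(Z) ≤ ρ₀.

*Proof.* We may assume Z ≠ {x}. By Lemma 6(a), all edges at x belong to Γ. So the Γ-component C of x has an edge, and all its types have nonzero vectors.

Consider an edge ab of G that is not in Γ. Its entries satisfy α=β ≠ γ. On m levels, it has determinant (γ−α)^{m−1}(γ+(m−1)α). This takes finitely many values only if α=0 and γ=±1.

Moreover, a or b has vector zero. Otherwise, border this m×m matrix γI by a nonzero constant row and a nonzero constant column from other levels. The determinants would grow linearly in m.

An *extension* of the band adds types while keeping x rigid, such that the new rows and columns of α and β are common linear combinations of old ones. We claim that for each z ∈ Z there is an extension in which the vector of z lies in the span of the vectors of the Γ-component of x. Applying this to each z in turn, and then using Lemma 13, proves the lemma.

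Use induction on the length r of a shortest G-path z₀,…,z_r=z starting in C. The case r=0 is trivial. Otherwise z₀z₁ is not in Γ, so z₁ has vector zero. This settles r=1.

Let r ≥ 2, and say z₁ is a row type. Its γ-entries at z₀ and z₂ are ±1, and its other entries on the path are zero.

Form a new level i from all types at level 2i and a copy of the path at level 2i+1. Take the Schur complement at the entry (z₁,z₂) in every copy. This removes the copies of z₁ and z₂, and replaces the copy of z₀ by z₀′=z₀±z₂. It changes nothing else. Each new subdeterminant is, up to sign, an old one using the same lines and some pivot lines. So this is an extension.

The type z₀ has a Γ-neighbor in C, and z₂ has none. So z₀′ belongs to the new Γ-component of x. If r=2, the vector of z₂ is ±(z₀′−z₀), as required. If r>2, then z₀′,z₃′,…,z_r′ is a shorter G-path, and the copy z_r′ has the same vector as z. Apply induction. ∎

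## 7. Proof of Theorem 2

We need bounded certificates for many connectivities in a single tableau.

**Lemma 15.** For every t there is f=f(t,𝒮) with the following property. Let V be an 𝒮-matrix, and let K=K₁⊔…⊔K_N be a set of lines with κ(K_j,K∖K_j) ≥ t for all j.

Then [I|V] has a basis of determinant ±1 that agrees with the row basis on K, and whose tableau V′ satisfies V′[K]=V[K]. Moreover, for every j there is F_j ⊇ K_j with |F_j∖K_j| ≤ f and

κ_{V′[F_j]}(K_j, (F_j∩K)∖K_j) ≥ t.

*Proof.* Call a basis *faithful* if it has determinant ±1, agrees with the row basis on K, and has the tableau V[K] on K.

*Making the faithful basis unique.* If two faithful bases disagree on e, both deletion and contraction of e retain a faithful basis. One of the two also retains all the bounds on κ. Otherwise, some Y with Y∩K=K_j has λ_{M∖e}(Y)<t, and some Z with Z∩K=K_{j′} has λ_{M/e}(Z)<t. Apply (1) to Y and Z if j=j′, and to Y and the complement of Z otherwise. In both cases we get 2t−2 ≥ 2t−1.

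Repeating this gives a minor that has all the bounds and exactly one faithful basis. Let V′ be the tableau at the corresponding original basis.

Fix j, and put S=K_j and T=K∖K_j. In this minor, choose a minimal F disjoint from K such that W=V′[K∪F] has κ(S,T) ≥ t. We bound |F|, and may assume F ≠ ∅.

*Nested separations.* By minimality, κ_W(S,T)=t, and for every e ∈ F there are sets Z_e and Z_e+e that both attain this minimum. The sets attaining it are closed under union and intersection. So a maximal chain of them runs from S to S∪F and adds one element at a time. This orders F as e₁,e₂,… so that every Z_i=S∪{e₁,…,e_i} has λ_W(Z_i)=t.

Let *choice 0* select the rows in F, and let *choice 1* select the columns in F. By Tutte's linking theorem, contracting some subset of F and deleting the rest gives a minor with λ(S)=t. By minimality of F, this subset is choice 1.

*Pumping.* By Lemma 3, the flattening at Z_i has at most |𝒮|^{2^t} different rows. Number these rows. For i<i′, making choice 0 or choice 1 on e_{i+1},…,e_{i′} defines a map from the rows at Z_i to the rows at Z_{i′}.

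The map for choice 1 is injective. Indeed, consider the columns of the flattening at Z_i that use choice 1 on all later elements of F. They contain the flattening of Tutte's minor, which has rank 2^t. So they span all columns, and they distinguish different rows.

Color each pair i<i′ by the numbers of rows and the two maps. If F is large, Ramsey's theorem gives a monochromatic triple i<i′<i″. Both maps are then idempotent, so the map for choice 1 is the identity.

Consequently, switching from choice 0 to choice 1 on e_{i′+1},…,e_{i″} changes no determinant, whichever subset of K is selected. This gives a second faithful basis, a contradiction. So |F| is bounded.

*Shrinking T.* If F=∅, keep t lines of T that witness λ(S) ≥ t. Otherwise, keep t lines of T that witness λ_W(S∪F)=t. On S∪F, the other lines of T are linear combinations of these. Removing them therefore changes no λ(Z) with Z ⊆ S∪F. ∎

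**Proof of Theorem 2.** Suppose there are 𝒮-matrices with arbitrarily large well-linked sets of rigid lines.

Call a band *linked* if G is connected, it has at least two types, and some type x has the following property. There are arbitrarily long realizations, by tuples without repeated lines, in which the lines of type x are distinct, rigid, and form a well-linked set.

A well-linked set of size at least four has no two equal rows and no two equal columns. So (E) gives a linked band. Every linked band has 1 ≤ rank Γ ≤ ρ₀, by Lemmas 6(a) and 14. Choose one with rank Γ maximum. Let it have s types, put h=s+2, and fix L>ρ₀+4hs.

*A new band.* Take a long realization and retain every second inner level. Lines at different retained levels are distinct. Indeed, each line is nonconstant on a neighboring type across its own level, whereas lines two or more levels away are constant there.

Divide the retained levels into at least two blocks K₁,K₂,… of L consecutive levels, and let K be their union. The lines of type x give κ(K_j,K∖K_j) ≥ L.

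Apply Lemma 15 with t=L. Changing to a basis of determinant ±1 preserves 𝒮-matrices, rigidity and λ. Enlarge each F_j so that it contains the entire old level of each of its lines in K.

Extract a band (α′,γ′,β′) from the tuples F_j. Make the old types, the positions in the block, and all comparisons between old levels homogeneous. Write (z,i), with 1 ≤ i ≤ L, for the new types coming from K_j. Call them *block types*. Call the other types coming from K *outside types*. In the finite matrix γ′,

κ(block types, outside types) ≥ L.  (2)

Between block types, α′ and β′ agree with α and β. Since G is connected and Γ ≠ 0, all block types lie in one component C of G′. The band on C is linked.

*Outside types.* Consider a group of outside types that forms one old level in each tuple. By homogeneity, there are three cases.

1. The old level is the same in all tuples. Then its types are isolated in G′.
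2. The old level varies, but stays on one side of all selected blocks. Then the group carries a copy of the old band, possibly reversed. The matrix Γ′ vanishes between this group and the block types. If the group met C, it would lie in C, and Γ′ on C would have rank at least 2·rank Γ. This contradicts maximality.
3. The old level in tuple j lies after all earlier selected blocks and before all later ones. Then the group behaves as one additional old level, before or after the block. Call its types *near*.

So every outside type in C is near.

*A small separation.* An old Γ-edge gives arcs of H′ from earlier to later levels. This holds within the block, and between the block and a near level. An old edge of G outside Γ gives arcs in both directions within each level.

Every old type is joined to x by a walk that uses between 1 and h edges of Γ. Put u=(x,h+1) and v=(x,L−h). It follows that:

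- every block type with 2h<i≤L−2h lies on a directed walk from u to v;
- every near type before the block reaches u;
- v reaches every near type after the block.

Let Z be the set of all types on directed walks from u to v. Then Z ⊆ C. Since u and v are rigid, Lemma 6(a) shows that Z contains no near type. So Z contains no outside type.

Let b ∉ Z be a column type. If u does not reach b, there is no arc from Z to b. So γ′ agrees with β′ in column b on the rows of Z. If u reaches b, then b does not reach v, so there is no arc from b to Z. In this case γ′ agrees with α′ there.

The same argument applies to row types outside Z. By Lemma 14,

λ_{γ′}(Z) ≤ ρ(C) ≤ ρ₀.

Add to Z the at most 4hs missing block types. The resulting set separates the block types from the outside types, and it has λ ≤ ρ₀+4hs<L. This contradicts (2), and completes the proofs of Theorems 2 and 1. ∎
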